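# A gapped path from the dimerized spin ladder to the $S=1$ Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dimerized $S=\frac12$ ladder and the antiferromagnetic $S=1$ Heisenberg chain are in the same phase. They are joined by a path of finite-range, translation- and rotation-invariant Hamiltonians with a unique ground state and a uniform gap on all long rings. The Heisenberg chain is joined to the AKLT chain in the same way. Its gap extends to odd rings, to all weak finite-range perturbations, and to ladders with strong but finite ferromagnetic diagonal exchange. These results follow from a classification theorem for gapped chains that assumes no matrix product structure and no frustration freeness. The Majumdar–Ghosh point lies on the common boundary of two distinct phases.

## 1. Introduction

Two-leg spin ladders have a gap in two limits that look quite different. Pairs of spins can freeze into singlets, or they can lock into triplets and form a Haldane chain. Numerical work by Hida [1] and White [2] suggested that no transition separates these limits. Brehmer, Mikeska and Neugebauer [3] studied the question for the ladder

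$$
H=\sum_{j=1}^L\Big[\vec S_{1,j}\cdot\vec S_{2,j}+\frac\alpha2\sum_{i=1}^2\vec S_{i,j}\cdot\vec S_{i,j+1}+(1+\gamma)\,\vec S_{1,j}\cdot\vec S_{2,j+1}\Big].\tag{1}
$$

We regard each diagonal pair as one site, with spin $\vec T_j=\vec S_{1,j}+\vec S_{2,j+1}$ and singlet projector $n_j$. The following parts of the $\alpha$–$\gamma$ plane will concern us.

- The *disorder line* $\gamma=\alpha-1$, $0\le\alpha<1$, runs from the dimer point $(0,-1)$ towards the Majumdar–Ghosh (MG) point $(1,0)$. Its ground state is the product of rung singlets [4].
- The quadrant $\alpha\ge0$, $\gamma\le-1$ is *unfrustrated*.
- The *Haldane limit* $\gamma\to-\infty$ gives the $S=1$ Heisenberg chain. In the ladder Hilbert space we represent this chain by
$$H_*=\sum_j\big(\tfrac14\vec T_j\cdot\vec T_{j+1}+n_j\big).$$

From matrix product (MP) trial states and Lanczos data, ref. [3] argued that the dimer point, the MG point and the Haldane limit share one phase. Kolezhuk and Mikeska [5] then found models with exact MP ground states that interpolate between dimers and the Affleck–Kennedy–Lieb–Tasaki (AKLT) state [6]. These do not reach the Heisenberg chain.

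The general theory leaves the same step open. MP states are classified by their edge spins [7], and translation-invariant paths between them are known [8]. The edge index is an invariant of general gapped chains [9]. Its completeness has been proved, with auxiliary spins allowed, for states assumed to be short-range entangled [10]. That all chains with a unique gapped ground state can be connected is stated in [9] as a belief, even in the absence of symmetry.

The Haldane gap itself was recently proved on even rings by OpenAI, with computer assistance [11]. Lu improved the bound and certified gaps in other reflection-positive models, and Richards-Smith treated an anisotropic chain [12]. Tasaki proved uniqueness of the translation-invariant ground state, also for very weak anisotropy [13], and showed that its index is nontrivial [14]. To our knowledge, no gapped path from the Heisenberg chain to a solvable model has been established. We construct one here.

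An *interaction* is a translation-invariant sum $H=\sum_jh_j$ of finite range. It is *symmetric* if each $h_j$ is rotation invariant. A *gapped path* is a continuous path of interactions, made of finitely many straight segments, with the following property: for some $L_0$ and $\Delta_0>0$, every point of the path has a unique ground state and a gap at least $\Delta_0$ on every ring with $L\ge L_0$. Two symmetric interactions are *in the same phase* if a symmetric gapped path joins them.

We call an interaction *regular* if it satisfies two conditions on the infinite chain:

- **(U)** Exactly one translation-invariant state $\omega$ minimizes the energy per site. Equivalently [15], there is exactly one translation-invariant ground state.
- **(G)** For some $\Delta>0$ and all local $O$, $\ \omega(O^*[H,O])\ge\Delta\big(\omega(O^*O)-|\omega(O)|^2\big)$.

Theorem 2.1 of [13], which rests on the numerical certificates of [11], states that the $S=1$ Heisenberg chain is regular. This is our only computer-assisted input, and Theorem 1 does not use it.

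For a regular symmetric interaction with integer site spins, the Schmidt vectors of a half-chain carry only integer or only half-integer spins. We call this its *type*.

**Theorem 1.**
(i) *A regular interaction has a unique ground state and a uniform gap on all sufficiently long rings. This persists under all sufficiently weak perturbations of any given finite range, which need not be symmetric or translation invariant.*

(ii) *Let the site space consist of integer spins and contain spin 1. Then two regular symmetric interactions of the same type are in the same phase. If no symmetry is imposed, any two regular interactions on a common site space are joined by a gapped path.*

**Theorem 2.**
(a) *The $S=1$ Heisenberg chain and the AKLT chain are in the same phase.*

(b) *There are constants $\mu_*,c_*>0$ such that one phase of the ladder contains all of the following:*

- *an open neighbourhood of the disorder line, including the dimer point;*
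- *the Heisenberg chain $H_*$;*
- *all points with $\alpha\ge0$ and $\gamma\le-1-\mu_*(1+\alpha)$, where the gap on long rings is at least $c_*(1+\alpha)$;*
- *every regular point of the unfrustrated quadrant.*

(c) *Regular symmetric interactions on the ladder form exactly two phases, and the MG point is a limit point of both.*

In section 2 we approximate a regular ground state by an MP state with a controlled correlation length. In section 3 we turn local closeness of states into gapped paths and prove Theorem 1. Section 4 treats the ladder, and section 5 contains our conclusions.

## 2. Matrix-product states for gapped chains

We begin with the entanglement between two half-chains. Intervals are written $(x,y]$, the site dimension is $d\ge2$, and $C,c$ denote positive constants independent of all lengths.

Call a pure translation-invariant state $\psi$ *split* if its GNS space is a product $\mathcal H_-\otimes\mathcal H_+$, with the half-chains $(-\infty,0]$ and $(0,\infty)$ acting irreducibly on the two factors. Half-chains then have density matrices. Write $\Omega$ for the GNS vector and $\rho=\rho_{(0,\infty)}$, and put

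$$
\epsilon_\ell(\psi)=\big\|\rho_{(-\infty,0]\cup(\ell,\infty)}-\rho_{(-\infty,0]}\otimes\rho_{(\ell,\infty)}\big\|_1 .
$$

This quantity is nonincreasing in $\ell$.

If $\psi$ is rotation invariant, rotations act projectively on $\mathcal H_+$. The action lifts to a unique representation $U_+$ of $SU(2)$, which commutes with $\rho$. The sign $U_+(-1)=\pm1$ is the type.

We use two known facts about the ground state $\omega$ of a regular interaction. It is split [16]. Its connected correlations between observables $O$ on $(-\infty,0]$ and $O'$ on $(\ell,\infty)$ are bounded by $Ce^{-c\ell}\|O\|\|O'\|$, whatever the sizes of the supports [17]. The first lemma is a variant of Hastings' area-law estimates [18].

**Lemma 1.** *For such $\omega$, the eigenvalues of $\rho$ beyond the $D$ largest sum to at most $CD^{-c}$, and $\epsilon_\ell(\omega)\le Ce^{-c\ell}$.*

*Proof.* Let $H$ be the GNS Hamiltonian and $h_\partial$ the sum of the terms crossing the cut. The unitary $e^{it(H-h_\partial)}$ preserves both half-chain algebras, so it is a tensor product. For $|t|\le s$, the Lieb–Robinson bound approximates $e^{itH}e^{-it(H-h_\partial)}$ within $Ce^{-cs}$ by a unitary on $O(s)$ sites.

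Fix a product vector $\xi$ not orthogonal to $\Omega$. Average $e^{itH}\xi$ over a Gaussian of variance $s$, restricted to $|t|\le s$. By (G), the vector $\langle\Omega|\xi\rangle\Omega$ is then within $Ce^{-cs}$ of an average of unit vectors of Schmidt rank at most $e^{Cs}$. The mean of $\lceil e^s\rceil$ independent samples reproduces this average with mean square error at most $e^{-s}$. Hence $\Omega$ is within $Ce^{-cs}$ of a vector of Schmidt rank $e^{C's}$, which is the first claim.

Next compress both half-chains in the definition of $\epsilon_\ell$ to their $D$ leading Schmidt vectors. Each of the $D^4$ remaining matrix elements is a connected correlation. Thus $\epsilon_\ell\le CD^{-c}+CD^4e^{-c\ell}$. Take $D=\lceil e^{c'\ell}\rceil$ with $c'$ small. ∎

An MP tensor is a linear map $B=\sum_s|s\rangle\otimes B^s:\mathcal V\to\mathbb C^d\otimes\mathcal V$, with $\mathcal V$ finite dimensional. It is *covariant* if it intertwines the actions of $SU(2)$. Let $B_k$ be its $k$-fold iterate and $\mathcal E_B(\sigma)=\sum_sB^s\sigma B^{s*}$ its transfer operator. Maps on matrices carry the norm induced by the trace norm.

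Call $B$ *dominant* if $\mathcal E_B$ has an algebraically simple eigenvalue $r>0$ of strictly largest modulus. The corresponding spectral projection is $\Pi(\sigma)=\sigma_B\operatorname{Tr}(R_B\sigma)$, where $\sigma_B,R_B\ge0$ and $\operatorname{Tr}\sigma_B=1$. For $O$ on $k$ sites, define

$$
\omega_B(O)=r^{-k}\operatorname{Tr}\big[(O\otimes R_B)B_k\sigma_BB_k^*\big],\qquad
\eta_\ell(B)=\|R_B\|\big(\operatorname{Tr}\sqrt{\sigma_B}\big)^2\big\|(\mathcal E_B/r)^\ell-\Pi\big\|.\tag{2}
$$

Both expressions are continuous on the open set of dominant tensors. Neither changes if $\mathcal V$ is enlarged and $B$ is padded with zeros.

The tensor is *normal* if the products of the $B^s$ of some fixed length span all matrices. It is then dominant and $\omega_B$ is split [19]. The GNS vector has the form $\sum_i\sqrt{\sigma_i}\,e_i\otimes Z|i\rangle$, where $\sigma_B=\sum\sigma_i|i\rangle\langle i|$, the $e_i$ are orthonormal, and $Z^*Z=R_B$. Tracing out $\ell$ sites applies $(\mathcal E_B/r)^\ell$ to each $|i\rangle\langle k|$. Applying $\Pi$ instead gives the product of the marginals. Therefore

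$$
\epsilon_\ell(\omega_B)\le\eta_\ell(B)\qquad(B\text{ normal}).\tag{3}
$$

The next lemma is a symmetric version of the connectedness results in [8].

**Lemma 2.** *Let $\mathcal V$ contain $m$ copies of each spin $j_0,j_0+1,\dots,j_1$, where $j_0\in\{0,\frac12\}$ and $j_1\ge2$, and let the site space contain spin 1. The normal tensors form a dense connected subset of the covariant tensors. Without symmetry the same holds for every $\mathcal V$.*

*Proof.* The tensors form a complex vector space, and failure to span at a given length is an algebraic condition. A complex line through a normal tensor thus contains only finitely many non-normal ones. It suffices to find one normal tensor.

A tensor is normal if its matrices generate the full matrix algebra and its period is one. If the period is $p$, all products whose length is not divisible by $p$ are traceless [19]. Without symmetry we can therefore use the all-ones matrix together with a diagonal matrix with distinct positive entries.

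With symmetry we use only the Cartesian components $B^x,B^y,B^z$ of a physical spin 1, and take them Hermitian. On spin $j$ put $J^a\otimes M_j$, where $J^a$ are the spin matrices and $M_j$ is real and diagonal. From spin $j$ to spin $j+1$ put a nonzero vector operator tensored with $F_j$. Here $F_j$ is the unitary $m\times m$ Fourier matrix for $j>0$, and $F_0=\operatorname{diag}(1,\dots,m)$.

The scalar $\sum_a(B^a)^2$ acts on the copies of spin $j$ as the diagonal matrix
$$j(j+1)M_j^2+c_jF_j^*F_j+c_j'F_{j-1}F_{j-1}^*,$$
with $c_j,c_j'>0$ whenever the corresponding block is present. For generic $M_j$ all these entries are distinct. The algebra then contains the projector onto each multiplet, hence its spin matrices, hence all operators on it. The off-diagonal blocks connect all multiplets, so the algebra is full.

Finally, $\operatorname{Tr}(B^x)^2>0$, and $\operatorname{Tr}B^xB^yB^z$ is a polynomial in the $M_j$ with nonzero cubic part. The period is therefore generically one. ∎

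We now truncate the exact ground state. Local MP approximations are well known [20]. We need in addition that the approximant decorrelates within the length on which it is accurate.

**Lemma 3.** *Let $\omega$ be the ground state of a regular interaction and $\theta>0$. There are $\ell$ and a dominant $B$ such that $\epsilon_\ell(\omega)<\theta$, $\eta_\ell(B)<\theta$, and $\|\omega-\omega_B\|<\theta$ on $14\ell$ sites. In the symmetric case $B$ is covariant, with bond spins of the type of $\omega$.*

*Proof.* Splitting off site 1 and translating the rest back defines a unitary $A:\mathcal H_+\to\mathbb C^d\otimes\mathcal H_+$ with $\mathcal E_A(\rho)=\rho$. In the symmetric case it is covariant, by uniqueness of $U_+$. Let $P$ project onto the eigenvalues of $\rho$ that are at least $\lambda$. Put $B=(1\otimes P)A$ on $\operatorname{ran}P$, and $\rho_P=P\rho P$.

We have $\operatorname{rank}P\le1/\lambda$. Lemma 1 with $D=\lceil\lambda^{-1/2}\rceil$ gives $\operatorname{Tr}\rho(1-P)\le C\lambda^c$. Choose $n=\lceil C_1\log(1/\lambda)\rceil$ with $C_1\ge1$ so large that $\epsilon_n\le\lambda^2$. Put $p=n^3$ and $\ell=n^4$. Below, $o(1)$ refers to $\lambda\to0$.

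For $\sigma\ge0$ on $\operatorname{ran}P$ with $\operatorname{Tr}\sigma\le1$, we have

$$\|\mathcal E_A^n\sigma-\rho\operatorname{Tr}\sigma\|_1\le\lambda,\tag{4}$$
$$\|A_k\rho A_k^*-B_k\rho_PB_k^*\|_1\le C(k+1)\lambda^{c},\tag{5}$$
$$\|\mathcal E_A^n\sigma-\mathcal E_B^n\sigma\|_1\le2\big[n(\operatorname{Tr}\sigma-\operatorname{Tr}\mathcal E_B^n\sigma)\big]^{1/2}.\tag{6}$$

For (4), write $\sigma=\operatorname{Tr}_-[(Y\otimes1)|\Omega\rangle\langle\Omega|]$ with $0\le Y\le1/\lambda$, and use the definition of $\epsilon_n$. For (5), telescope $(A_k-B_kP)\Omega$. Each term is a contraction applied to some $(1-P)A_i\Omega$, whose squared norm is $\operatorname{Tr}\rho(1-P)$. For (6), purify $\sigma$ to a vector $\xi$ and telescope in the opposite order. The $i$-th term is an isometry applied to $(1-P)AB_{i-1}\xi$, whose squared norm is the trace lost in step $i$. Then apply Cauchy–Schwarz.

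Start from any state $\sigma$ on $\operatorname{ran}P$, and divide $p$ applications of $\mathcal E_B$ into $n^2$ runs of length $n$. Some run loses trace at most $n^{-2}$. By (4) and (6), the output of that run is within $2n^{-1/2}+\lambda$ of a multiple of $\rho$. By (5) and contractivity, it stays within $o(1)$ of that multiple during the remaining steps. By linearity,

$$
\|\mathcal E_B^p-\Pi_0\|=o(1),\qquad \Pi_0(\sigma)=\rho_P\,\frac{\operatorname{Tr}\mathcal E_B^p\sigma}{\operatorname{Tr}\mathcal E_B^p\rho_P}.
$$

The map $\Pi_0$ is a rank-one idempotent of norm $1+o(1)$. Integrating the resolvent over $|z-1|=\frac12$ shows that $B$ is dominant, with

$$r^p=1+o(1),\qquad\Pi=\Pi_0+o(1),\qquad\|\mathcal E_B^p(1-\Pi)\|=o(1).$$

None of these estimates involves the dimension. They imply $\sigma_B=\rho_P+o(1)$, $\|R_B\|=1+o(1)$ and $\operatorname{Tr}R_B\rho_P=1+o(1)$. Since $\ell=np$,
$$\eta_\ell(B)\le2\lambda^{-1}(o(1))^n\to0.$$

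For $k=14\ell$, (5) gives $B_k\sigma_BB_k^*=A_k\rho A_k^*+o(1)$. The positive bond operator $1-R_B/\|R_B\|$ has expectation $o(1)$ in this state. Up to normalization, $R_B$ can therefore be dropped from (2) with error $o(1)$, and $\omega_B=\omega+o(1)$ on $k$ sites. ∎

## 3. Gap estimates for general spin chains

In this section we derive a sufficient condition for a gap that is preserved under convex combinations. We then verify it for the Hamiltonians that make up the path.

### A convex criterion

Consider a ring of at least 30 blocks $b$, of arbitrary finite dimensions, and a unit product vector $\phi=\bigotimes\phi_b$. Put $q_b=1-|\phi_b\rangle\langle\phi_b|$ and $N=\sum q_b$. If a Hermitian $Y$ is supported in $X$ and $Y\phi=0$, then

$$
\pm Y\le\|Y\|\sum_{b\in X}q_b.\tag{7}
$$

The next lemma follows the spectral-flow approach to gap stability [21]. Yarotsky [22] proved a related bound that is also polynomial in the gap.

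**Lemma 4.** *Let $H_0=\sum(g_b+m_b)$ and $V=\sum v_b$ have Hermitian terms. Suppose $m_b$ acts on block $b$, while $g_b$ and $v_b$ act within distance 12 of $b$, with $\|g_b\|\le1$ and $\|v_b\|\le\beta$. Suppose $H_0\phi=0$ and $H_0\ge\kappa N$, where $0<\kappa\le1$. If $\beta\le c_0\kappa^2$, with $c_0>0$ universal, then $H_0+V$ has a unique ground state and a gap at least $\kappa/2$.*

*Proof.* Let $\tau_t$ be the Heisenberg evolution of $H_s=H_0+sV$. Choose a real even Schwartz function $f$ with integral one and Fourier support in $(-\frac12,\frac12)$. Define

$$
\mathcal F_s(O)=\int\kappa f(\kappa t)\,\tau_t(O)\,dt,\qquad D_s=\int\kappa f(\kappa t)\int_0^t\tau_u(V)\,du\,dt,
$$

and solve $U_s'=iD_sU_s$ with $U_0=1$. Since $i[H_s,D_s]=\mathcal F_s(V)-V$,

$$
U_s^*H_sU_s=H_0+\int_0^s\sum_bU_{s'}^*\mathcal F_{s'}(v_b)U_{s'}\,ds'.\tag{8}
$$

Suppose the gap is at least $\kappa/2$ on $[0,s_1]$. On this interval $U_s\phi$ is the ground state [23], and it is an eigenvector of each $\mathcal F_s(v_b)$. After subtracting a constant, $Y_b=U_s^*\mathcal F_s(v_b)U_s$ therefore annihilates $\phi$.

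Lieb–Robinson bounds hold with constants independent of the on-site terms and of the block dimensions. They also hold for time-dependent interactions that decay faster than any power [23]. Thus, for every $p$, the operator $\mathcal F_s(v_b)$ can be localized within distance $k\lceil1/\kappa\rceil$ of $b$ with error $C_p\beta k^{-p}$. The corresponding term of $D_s$ obeys this bound with an extra factor $1/\kappa$.

Group the blocks into cells of about $1/\kappa$ blocks. On the cells, $D_s$ is a rapidly decaying interaction of strength $O(\beta/\kappa^2)=O(1)$. A second use of the Lieb–Robinson bound localizes $Y_b$ within distance $k\lceil1/\kappa\rceil$ with error $C\beta k^{-3}$.

Let $Y_{b,k}$ be the partial expectation of $Y_b$ in $\phi$ outside that distance, and put $Y_{b,0}=0$. Each difference $Y_{b,k}-Y_{b,k-1}$ annihilates $\phi$ and has norm at most $C\beta k^{-3}$. By (7),

$$
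\pm\sum_bY_b\le C\beta\sum_{k\ge1}k^{-3}\frac k\kappa\,N\le\frac\kappa4N
$$

if $c_0$ is small. By (8), the gap on $[0,s_1]$ is then at least $3\kappa/4$. Continuity in $s$ extends the interval to $[0,1]$. ∎

**Lemma 5.** *For each $0<a\le1$ there is $\delta>0$ with the following property. Let $G=\sum G_b$, where $G_b$ is Hermitian, acts within distance 6 of $b$, and has norm at most $J$, with $J\ge1$. Suppose*

$$
G_b\ge aq_b-\delta,\qquad\|G_b\phi\|\le\delta,\qquad|\langle\phi|[G,O]|\phi\rangle|\le\frac\delta J\|O\|\tag{9}
$$

*for all $b$ and all $O$ on at most 13 consecutive blocks. Then $G$ has a unique ground state and a gap at least $a/4$. The same holds after adding arbitrary one-block terms $m_b\ge0$ with $m_b\phi_b=0$.*

*Proof.* Sort the components of $G_b\phi$ by their first and last excited block:
$$G_b\phi=\langle G_b\rangle\phi+\sum_Iu_{b,I}\otimes\phi_{I^c}.$$
Here $I$ runs over the subintervals of the 13-block interval $X_b$ centred at $b$. The vector $u_{b,I}$ lies in the range of $q$ at both ends of $I$. Components with different $I$ are orthogonal. Put

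$$
\widehat G_b=G_b-\langle G_b\rangle-\sum_I\big(|u_{b,I}\rangle\langle\phi_I|+\text{h.c.}\big).
$$

Then $\widehat G_b\phi=0$ and $\widehat G_b\ge aq_b-C\delta$. Compressing this inequality to the orthogonal complement of $\phi_{X_b}$ gives $\widehat G_b\ge aq_b-C\delta\sum_{b'\in X_b}q_{b'}$. For small $\delta$ we obtain $\sum\widehat G_b\ge aN/2$.

Up to a constant, the remainder of $G$ is $\sum_I(|u_I\rangle\langle\phi_I|+\text{h.c.})$, where $u_I=\sum_bu_{b,I}$. For $O=|u_I\rangle\langle\phi_I|$ we have $\langle\phi|[G,O]|\phi\rangle=\|u_I\|^2$. Hence $\|u_I\|\le\delta/J$.

Divide the Hamiltonian by $2J$ and apply Lemma 4 with $\kappa=a/(4J)$ and $\beta=C\delta/J^2$. The condition $\beta\le c_0\kappa^2$ does not involve $J$. ∎

### Hamiltonians associated with a split state

The product vector will be obtained by cutting a split state $\psi$ with Uhlmann's theorem, as in [20]. All constants in this subsection are universal.

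The state $\rho_{(-\infty,0]\cup(\ell,\infty)}$ has rank at most $d^\ell$. The product of its marginals therefore has weight at least $1-\epsilon_\ell$ on its $d^\ell$ leading eigenvectors, and so does each marginal. Truncate the marginals on $(-\infty,-\ell]$ and $(\ell,\infty)$ to this rank, and purify them in $(-\ell,0]$ and $(0,\ell]$ respectively. Uhlmann's theorem gives a unitary $w_0$ on $(-\ell,\ell]$ such that $w_0\Omega$ is within $C\sqrt{\epsilon_\ell}$ of a product across the cut at 0. Let $w_x$ be its translate.

For $y-x\ge2\ell$, the vector $w_xw_y\Omega$ is close to a product across $x$ and to a product across $y$. Projecting onto the two outer factors produces a unit vector $\chi$ on $(x,y]$ with

$$
\|(1-|\chi\rangle\langle\chi|)\,w_xw_y\Omega\|\le C\sqrt{\epsilon_\ell}.\tag{10}
$$

Every sufficiently long ring can be divided into blocks $(x_b,x_{b+1}]$ with lengths between $3\ell$ and $4\ell$. Let $\phi$ be the product of the corresponding vectors $\chi$, and put

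$$W=\prod_bw_{x_b},\qquad\Phi=W^*\phi,\qquad Q_b=W^*q_bW.$$

The projector $Q_b$ acts in $(x_b-\ell,x_{b+1}+\ell]$. Applying (10) to a bounded number of consecutive blocks gives

$$
|\langle\Phi|O|\Phi\rangle-\psi(O)|\le C\sqrt{\epsilon_\ell}\,\|O\|\tag{11}
$$

for $O$ on at most 20 consecutive blocks. In particular $\psi(Q_b)\le C\sqrt{\epsilon_\ell}$. We apply Lemma 5 after conjugation by $W$, so we check (9) with $Q_b,\Phi$ in place of $q_b,\phi$. The blocks serve only in the proofs and do not enter the interactions.

A *test* for $\psi$, of scale $\ell$ and error $\theta$, is an operator $0\le k\le1$ on $(-7\ell,7\ell]$ such that

$$
\psi(k)\le\theta,\qquad Q\le2k+2\psi(Q)+\theta\quad\text{for all projectors }Q\text{ on }(-5\ell,5\ell].\tag{12}
$$

Its interaction is $K=\ell^{-1}\sum_jk_j$, summed over all translates.

Tests of error $C\sqrt{\epsilon_\ell}$ exist. Take $x=-6\ell$ and $y=6\ell$ in (10), and define $1-k=(w_xw_y)^*|\chi\rangle\langle\chi|w_xw_y$. Then (12) follows from (10) and

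$$Q\le2kQk+2(1-k)Q(1-k)\le2k+2\langle\chi|Q|\chi\rangle.$$

If $\psi$ is rotation invariant, averaging $k$ over rotations preserves (12). In the symmetric case we use only invariant tests.

**Lemma 6.** *There is a universal $\theta_0>0$ with the following property. If $\epsilon_\ell(\psi)\le\theta_0$, the straight segment between the interactions of two tests for $\psi$, with scales in $[\ell,2\ell]$ and errors at most $\theta_0$, is a gapped path.*

*Proof.* For a test of scale $\ell'$, put $G_b=\ell'^{-1}\sum_{x_b<j\le x_{b+1}}k_j$. The total weight in this sum lies between $\frac32$ and 4, and (12) applies to $Q_b$ for each $j$ in it. With (11) we obtain

$$
G_b\ge\tfrac12Q_b-C\sqrt{\theta_0},\qquad\|G_b\Phi\|^2\le4\langle\Phi|G_b|\Phi\rangle\le C\sqrt{\theta_0}.
$$

Only boundedly many $G_b$ overlap a given $O$, so the commutator in (9) is at most $C\theta_0^{1/4}\|O\|$. For small $\theta_0$, both tests satisfy (9) with $a=\frac12$ and $J=4$. So does every convex combination. ∎

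Choose a universal $\theta_1\le\theta_0/3$ such that $\epsilon_\ell\le\theta_1$ provides a test of error $\theta_0/3$, and call such $\ell$ *admissible*. All larger scales are then admissible too. By repeated use of Lemma 6, all tests of admissible scale and error at most $\theta_0$ give interactions in one phase. We call it the *phase of $\psi$*. It obeys the following rule:

> **(R)** If $\ell$ is admissible for $\psi$ and $\psi'$, and $\|\psi-\psi'\|\le\theta_1$ on $14\ell$ sites, then $\psi$ and $\psi'$ have the same phase.

Indeed, by (12) a test of error $\theta_0/3$ for $\psi$ is a test of error $\theta_0$ for $\psi'$.

### The original Hamiltonian

It remains to verify (9) for a regular interaction. Shift the energy so that $\omega(h_j)=0$, and label the terms so that $j\in\operatorname{supp}h_j$. Write $H_I=\sum_{j\in I}h_j$. Then $H_I\ge-C$ for every interval $I$. Otherwise, repeating the lowest state of $H_I$ periodically would give a negative energy per site.

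**Lemma 7.** *Let $\mathcal G=\ell^{-1}\sum_{t=1}^\ell H_{(x+t,y+t]}$ with $y-x\ge9\ell$. As $\ell\to\infty$, uniformly in $x,y$ and in projectors $Q$ on $(x+2\ell,y-\ell]$,*

$$
\mathcal G\ge\frac\Delta2Q-\Delta\,\omega(Q)-o(1),\qquad\omega(\mathcal G^2)\le\frac C\ell.
$$

*Proof.* Fix a scale $m\le\ell$ and use the cutting unitaries of scale $m$ at $x'=x+t$ and $y'=y+t$. Put $w=w_{x'}w_{y'}$. Given any state $\sigma$, we graft it into $\omega$ as follows: apply $w$ to $\Omega$, replace the contents of $(x',y']$ by the marginal of $w\sigma w^*$, and apply $w^*$. Call the result $\sigma'$. It agrees with $\sigma$ on $(x'+m,y'-m]$ and with $\omega$ outside $(x'-m,y'+m]$.

This operation has local Kraus operators. Summing (G) over them gives

$$
\sum_j\sigma'(h_j)\ge\Delta\big(1-\langle\Omega|\sigma'|\Omega\rangle\big)\ge\frac\Delta2\sigma(Q)-\Delta\,\omega(Q).
$$

The second step uses $Q\le2\omega(Q)+2(1-|\Omega\rangle\langle\Omega|)$.

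Consider the $O(m)$ terms $h_j$ that meet $(x'-m,x'+m]$. For these, $\sigma'(h_j)$ is the expectation of $w_{x'}h_jw_{x'}^*$ in a product of two marginals: that of $w_{x'}\Omega$ on the left of $x'$, and that of $w_{x'}\sigma w_{x'}^*$ on the right. It is linear in $\sigma$, and it is $O(\sqrt{\epsilon_m})$ when $\sigma=\omega$. The same holds at $y'$. We thus have the operator inequality

$$
H_{(x',y']}+E_{x'}+E'_{y'}\ge\frac\Delta2Q-\Delta\,\omega(Q).\tag{13}
$$

Here $E_{x'}$ and $E'_{y'}$ are translates of local operators that depend only on $m$, and $|\omega(E)|+|\omega(E')|\le Cm\sqrt{\epsilon_m}$.

If $\sigma(\mathcal G)\ge\Delta/2$, the first claim holds in the state $\sigma$. Otherwise, use $H_{(x+t,y+t]}\ge H_{(x+t,x+\ell]}-C$. The numbers $\sigma(H_{(x+t,x+\ell]})$ are bounded below and their average is bounded above. One of those with $t\le\sqrt\ell$ is therefore at most $C\sqrt\ell$, and so $\sigma(H_{(x,x+\ell]})\le C\sqrt\ell$.

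Now average $\sigma$ over the translations by $x+1,\dots,x+\ell$. As $\ell\to\infty$, any limit point of such averages is translation invariant and has nonpositive energy per site. By (U) it equals $\omega$. Compactness gives $\ell^{-1}\sum_t\sigma(E_{x+t})\to\omega(E)$, uniformly over the states in question. The right end is treated in the same way. Average (13) over $t$, let $\ell\to\infty$, and then let $m\to\infty$ using Lemma 1. This proves the first claim.

For the second claim write $\mathcal G=\sum f_jh_j$. Condition (G) gives $2\Delta\,\omega(\mathcal G^2)\le\omega([\mathcal G,[H,\mathcal G]])$. The sum
$$[H,\mathcal G]=\sum_{j<k}(f_k-f_j)[h_j,h_k]$$
has $O(\ell)$ nonzero terms, each with coefficient $O(1/\ell)$. Since $\omega$ is stationary,
$$\omega([\mathcal G,[h_j,h_k]])=\omega([\mathcal G-f_jH,[h_j,h_k]])=O(1/\ell).$$
Multiplying the three factors gives the bound. ∎

*Proof of Theorem 1.* Use the blocks of $\omega$ at a large scale $\ell$, and decompose the ring Hamiltonian as $H=\sum G_b$, where

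$$
G_b=\frac1{3\ell}\sum_{t=1}^\ell H_{(x_{b-1}+t,\;x_{b+2}+t]},\qquad J=C\ell.\tag{14}
$$

Lemma 7, (11) and $\omega([H,O])=0$ give

$$
G_b\ge\frac\Delta6Q_b-o(1),\quad\ \|G_b\Phi\|^2\le\frac C\ell+C\ell^2\sqrt{\epsilon_\ell},\quad\ |\langle\Phi|[H,O]|\Phi\rangle|\le C\ell\sqrt{\epsilon_\ell}\,\|O\|.
$$

By Lemma 1, $\epsilon_\ell$ decays exponentially. For large fixed $\ell$, (9) therefore holds with $a=\min(\Delta/6,\frac12)$ and with $\delta/2$ in place of $\delta$. A perturbation of range at most $\ell$ and strength $\beta$ changes the quantities in (9) by $O(\ell\beta)$. This proves (i).

A test for $\omega$ of scale $\ell$ and error $C\sqrt{\epsilon_\ell}$ satisfies the estimates in the proof of Lemma 6 with exponentially small errors. It thus satisfies (9) with the same $a$, $J$ and $\Phi$. The straight segment from $H$ to its interaction is gapped, so $H$ lies in the phase of $\omega$.

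Now take two regular interactions as in (ii). Apply Lemma 3 to both with $\theta=\theta_1$, and pad the two tensors into one space $\mathcal V$ as in Lemma 2. By density and the continuity of (2), we may replace them by normal tensors that obey the same strict inequalities. By (3) and (R), each ground state has the phase of its MP approximant.

For any normal $B$ we have $\eta_\ell(B)\to0$. Continuity and (R) then show that the phase of $\omega_B$ is locally constant on the normal tensors. These form a connected set by Lemma 2, so the two phases coincide. ∎

## 4. Results for generalized spin ladders

We now prove Theorem 2. We first check regularity, then determine the types, and finally treat finite $\gamma$ and the MG point.

### Regular points

On the disorder line, $H=(1-\alpha)H_{\rm dimer}+\alpha H_{\rm MG}$. The product of rung singlets is a ground state of both terms, and it is the unique gapped ground state of the first. The line is therefore regular, with $\Delta\ge1-\alpha$. A cut between two diagonal pairs severs one singlet, so the type is half-integer. The AKLT chain is also regular and of half-integer type [6].

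To see that $H_*$ is regular, consider the one-site channel that measures $n_j$ and replaces a singlet by the maximally mixed triplet. It preserves the expectation of every $\vec T_j\cdot\vec T_{j+1}$. A translation-invariant state thus has energy at least the $S=1$ minimum plus its singlet density, which gives (U).

For (G), decompose a local excitation according to the positions of its singlets, which $H_*$ conserves. The component without singlets obeys (G) for the $S=1$ chain. The channel turns any other component into a mixture of local excitations of that chain, with the same exchange energy. Its excitation energy under $H_*$ is therefore at least 1.

### Hidden order and the type

For the Heisenberg chain, the next lemma also follows from [13,14]. Our proof needs no gap for open chains and applies to ladders as well. It combines Marshall's sign rule with a selection rule for string order [24].

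**Lemma 8.** *The $S=1$ Heisenberg chain, and every regular point of the unfrustrated quadrant, are of half-integer type.*

*Proof.* Let $\mathcal M$ rotate every second site by $\pi$ about the $z$ axis. On even rings, $\mathcal M(H)$ has nonpositive off-diagonal elements in the $S^z$ product basis. Its ground-state projector therefore has nonnegative entries. By (U), the normalized ground-state projectors of $H$ converge to $\omega$. Hence $\omega(\mathcal M(O))\ge0$ for every local $O$ with nonnegative entries. The spin flip $F_j=-e^{i\pi T_j^x}$ is a permutation matrix fixed by $\mathcal M$.

Suppose the type is integer, and let $X$ be the $\pi$ rotation about $x$ in the representation $U_+$. Then $X$ commutes with the global $\pi$ rotation about $z$, so $X\Omega$ is invariant under that rotation. Since $\Omega$ is cyclic, there are local matrix units $O_1,O_2$ with
$$\langle\Omega|O_1X|\Omega\rangle\ne0,\qquad\langle\Omega|X^*O_2|\Omega\rangle\ne0.$$
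The second condition forces $O_2$ to be even under the $\pi$ rotation about $z$. Consequently $\mathcal M$ multiplies all translates of $O_2$ by the same sign.

Let $\mathsf T$ be the unitary translation. The string correlations
$$g(n)=\omega\big(O_1F_1\cdots F_n\,\mathsf T^nO_2\mathsf T^{-n}\big)$$
are then all nonnegative or all nonpositive. On the other hand, uniqueness of $U_+$ gives $F_1\cdots F_n=(-1)^nX\mathsf T^nX^*\mathsf T^{-n}$. By clustering, $\mathsf T^n\to|\Omega\rangle\langle\Omega|$ weakly, so

$$(-1)^ng(n)\to\langle\Omega|O_1X|\Omega\rangle\langle\Omega|X^*O_2|\Omega\rangle\ne0.$$

This is a contradiction. ∎

The interaction $H_*$ has the same ground state, and hence the same type, as the $S=1$ chain. Theorem 1 now gives part (a) of Theorem 2 and all of part (b) except the region of large negative $\gamma$.

### Approach to the Haldane limit

Put $\mu=-(1+\gamma)/(1+\alpha)$. Up to a constant, $H/(1+\alpha)$ is the value at $t=1$ of

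$$
H(t)=H_*+(\mu-1)\sum_jn_j+t\sum_jy_j,\qquad0\le t\le1.
$$

Here $y_j$ acts on sites $j,j+1$, and $\|y_j\|\le2$ for all $\alpha\ge0$. Its compression to two triplets vanishes, because each spin $\frac12$ compresses to $\vec T/2$.

Write $y_j=y_j^{\rm d}+y_j^{\rm o}$ for the parts that conserve and change $n_j+n_{j+1}$. Choose anti-Hermitian two-site operators $s_j=O(1/\mu)$ with $[s_j,\mu(n_j+n_{j+1})]=-ty_j^{\rm o}$. Conjugate $H(t)$ by the product of the $e^{s_j}$, arranged in at most three layers of disjoint bonds. This Schrieffer–Wolff step gives

$$
H_*+\sum_jz_j+(\mu-5)\sum_jn_j+\sum_jv_j,\qquad z_j=ty_j^{\rm d}+2(n_j+n_{j+1}).\tag{15}
$$

The $v_j$ have bounded range and norm $O(1/\mu)$. The $z_j$ are nonnegative, uniformly bounded, and annihilate states without singlets.

Construct $w_x$ and $\chi$ within the $S=1$ chain. Extend $w_x$ by the identity on states with a singlet in its support. Then $W$ commutes with each $n_j$, the vector $\Phi$ has no singlets, and (11) still holds.

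Fix $\ell$ so that the decomposition (14) of $H_*$ satisfies (9) with $\delta/2$, taking $J=C\ell$ large enough to accommodate the $z_j$ and $v_j$. Adding the $z_j$ to the $G_b$ preserves (9), since they are nonnegative and annihilate $\Phi$. For $\mu$ above a constant $\mu_*\ge5$, the $v_j$ use at most the remaining $\delta/2$. The terms $(\mu-5)n_j$ are allowed one-block terms in Lemma 5.

Thus $H(t)$ has a gap that is uniform in $L\ge L_0$, $t$, $\alpha$ and $\mu\ge\mu_*$. The segment from $H_*$ to $H(0)$ adds only allowed one-block terms and is gapped too. Rescaling by $1+\alpha$ completes part (b).

### The Majumdar–Ghosh point

By Theorem 1 there are at most two regular phases. The line $\alpha=1$, $\gamma>0$ is regular by the same argument as the disorder line, and its ground state is the product of diagonal singlets. Both lines end at the MG point.

Tasaki's twist argument [25] separates them. Let $\mathcal U=\exp(2\pi i\sum_jjT_j^z/L)$. Along a symmetric gapped path, $\|\mathcal U^*H\mathcal U+\mathcal UH\mathcal U^*-2H\|=O(1/L)$. The gap then forces $|\langle\mathcal U\rangle|^2\ge1-O(1/L)$ in the ground state. A $\pi$ rotation about $x$ shows that $\langle\mathcal U\rangle$ is real, so for large $L$ its sign is constant along the path. It equals $-\cos^L(\pi/L)$ for rung singlets and $+1$ for diagonal singlets. This proves part (c). ∎

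## 5. Conclusions

We have proved the hypothesis of Brehmer, Mikeska and Neugebauer that the dimer point and the $S=1$ Heisenberg chain are in the same phase, in the sense of a symmetric gapped path. The MG point belongs to the closure of this phase through its rung-singlet ground state. Its other ground state belongs to the second phase. The path preserves spin rotations and the unit translation, has finite range, and uses no auxiliary spins. The same construction connects any two regular chains when no symmetry is imposed.

The path contains multi-spin terms and need not preserve time reversal or reflection. We have no numerical values for its range, its gap or $\mu_*$, because Lemma 7 uses compactness. We have not shown that a gapped path exists within the $\alpha$–$\gamma$ plane itself. In particular, the isotropic ladder $(\alpha,\gamma)=(2,-1)$ is placed in this phase only if it is regular. Theorem 2 does show that the unfrustrated quadrant contains no other regular phase.
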